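\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cg}{\mathcal G}
\newcommand{\cn}{\mathcal N}
\newcommand{\cj}{\mathcal J}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Wave equations with power type noise]{Stochastic wave equations\\ with power type noise coefficients}
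\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniqueness for the one-dimensional wave equation driven by space-time white noise with coefficient $|u|^\ka$, where $\ka\in(0,1)$. When the initial position has no zero, pathwise uniqueness holds if and only if $\ka\ge\frac12$. From zero data, uniqueness fails, even in law, for every $\ka<1$. Hence no H\"older exponent below $1$ guarantees uniqueness, which answers a question of Gomez, Lee, Mueller, Neuman and Salins. The proofs have two ingredients: (i) Occupation estimates along characteristics. (ii) A level by level bound on the time during which two solutions can stay close to each other.
\end{abstract}

\maketitle

\section{Introduction}

The object of this paper is the stochastic wave equation
\begin{equation}\label{eq:swe}
\partial_t^2u=\partial_x^2u+\si(u)\dot W,\qquad u(0,\cdot)=u_0,\quad \partial_tu(0,\cdot)=v_0,
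\end{equation}
where $(t,x)\in\R_+\times\R$ and $\dot W$ is a space-time white noise. Throughout, $u_0$ is locally Lipschitz, $v_0$ is measurable and locally bounded, and
\begin{equation}\label{eq:sigma}
\si(\xi)=\beta+|\xi|^\ka,\qquad \beta\ge0,\quad \ka\in(0,1).
\end{equation}
The pure power $\beta=0$ is the main example. We ask for which $\ka$ the noise and the data determine the solution.

The corresponding question has been answered for ordinary and parabolic equations. For one-dimensional It\^o equations, Yamada and Watanabe \cite{YW} proved pathwise uniqueness for $\frac12$-H\"older coefficients. For the heat equation with white noise the critical exponent is $\frac34$. Uniqueness above it is due to Mytnik and Perkins \cite{MP}, and the endpoint is the subject of the recent preprint \cite{LXY}. Mueller, Mytnik and Perkins \cite{MMP} showed that $|u|^\ka$ produces nonzero solutions from zero data when $\ka<\frac34$.

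Much less is known about \eqref{eq:swe}. The Lipschitz theory is classical \cite{CN,Walsh}, and locally Lipschitz coefficients of superlinear growth are treated in \cite{MS}. For a damped wave equation, Han \cite{Han} obtained uniqueness in law when $\si$ is uniformly nondegenerate and H\"older of order larger than $\frac34$. Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS} raised the problem of finding the critical H\"older regularity for uniqueness in \eqref{eq:swe}. As a first step they studied the ordinary equation $\ddot X=|X|^\ka\dot B$. They proved pathwise uniqueness for $\ka>\frac12$ and nonzero data, and nonuniqueness from zero data for all $\ka<1$. We know of no earlier result deciding pathwise uniqueness for \eqref{eq:swe}--\eqref{eq:sigma} for any $\ka<1$. Our first theorem gives the exact threshold.

\begin{theorem}\label{thm:main}
Let $\si$ be given by \eqref{eq:sigma}, and assume that $u_0$ has no zero.
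\begin{itemize}
\item[(A)] If $\ka\ge\frac12$, then \eqref{eq:swe} has a strong solution and pathwise uniqueness holds.
\item[(B)] If $\ka<\frac12$, then there are two solutions, with the same noise and the same data, which differ with positive probability in every backward light cone. Moreover, there is no solution for which each $u(t,x)$ is a function of the noise in the backward light cone of $(t,x)$.
\end{itemize}
\end{theorem}

The assumption on $u_0$ does not keep the solution away from the singularity of $\si$, since $u$ changes sign with positive probability in arbitrarily short time (Lemma \ref{lem:sign}). Part (B) includes the uniformly elliptic coefficient $1+|\xi|^\ka$, for which the one-dimensional It\^o equation is pathwise unique \cite{Nakao}. For vanishing data the threshold is different.

\begin{theorem}\label{thm:zero}
Let $\si(\xi)=|\xi|^\ka$ with $\ka\in(0,1)$, and let $u_0=v_0=0$. Then \eqref{eq:swe} has a solution which is almost surely not identically zero. Thus pathwise uniqueness and uniqueness in law both fail.
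\end{theorem}

In particular, the critical H\"older exponent for the wave equation is $1$.

Our nonuniqueness proofs start from an idea used by Chakraborty and Tindel \cite[Section 4]{CT} for rough differential equations with power coefficients, following the Young case in \cite{LNT}. They split a neighborhood of the origin into levels. On each level the smallness of the coefficient gives improved regularity estimates, and these are played against the roughness of the signal to bound the time spent on the level. We apply this scheme to the gap $D$ between two solutions. The bounds on the times are summable, so a gap of arbitrarily small size becomes macroscopic. The roughness which drives $D$ out of a level is produced by $D$ itself, and is carried along characteristics without loss.

The exponent $\frac12$ has a simple explanation. Since $u$ has local times along characteristics, a small gap $d$ generates noise of variance proportional to
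\[
\int_{-1}^1|\si(\xi+d)-\si(\xi)|^2\,d\xi .
\]
This is of order $d^2$ for $\ka>\frac12$, of order $d^2\log(1/|d|)$ for $\ka=\frac12$, and of order $|d|^{1+2\ka}$ for $\ka<\frac12$. In the last case the amplification takes place only near the zeros of $u$. The main difficulty is to exclude that $D$ is small precisely there, and this is done in Proposition \ref{prop:level}.

Several other tools are borrowed. Martingales along characteristics belong to the two-parameter calculus of \cite{CW,Walsh}. Local times were used for pathwise uniqueness by Le Gall \cite{LG}. Barlow \cite{Barlow} disproved uniqueness for It\^o equations by showing that a small gap must grow. Testing for strong solutions by a slight rotation of the noise goes back to Tsirelson \cite{Ts}.

Section \ref{sec:notions} collects the two-parameter notions that we need. Section \ref{sec:uniq} contains two facts on non-vanishing data and the proof of Theorem \ref{thm:main}(A). In Section \ref{sec:non} we introduce the levels and prove Theorem \ref{thm:zero}, and then Theorem \ref{thm:main}(B).

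\smallskip
\noindent\textbf{Notations.}
\begin{enumerate}
\item We write $X\lesssim Y$ if $X\le cY$ with a deterministic constant $c$, and $X\asymp Y$ if also $Y\lesssim X$.
\item The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and that of $L^1(\R)$ is $\|\cdot\|_{L^1}$.
\item Filtrations indexed by a real parameter are augmented in the usual way.
\end{enumerate}

\section{Two-Parameter Notions}\label{sec:notions}

\subsection{Solutions and light cones}
Set $a=(t+x)/\sqrt8$ and $b=(t-x)/\sqrt8$. For $z=(a,b)$ let $s(z)=a+b$, which is a multiple of the time $t$. Define
\[
\HH=\{z: s(z)\ge0\},\qquad C(z)=\{(a',b')\in\HH: a'\le a,\ b'\le b\}.
\]
A \emph{cone} is a set $C(z)$ with $s(z)>0$. Squares always have sides parallel to the $a$ and $b$ axes. In these coordinates $W/2$ is a standard white noise, which we rename $W$. The mild form of \eqref{eq:swe} becomes
\begin{equation}\label{eq:mild}
u(z)=I(z)+\int_{C(z)}\si(u)\,dW,
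\end{equation}
where the free wave $I$ is deterministic and locally Lipschitz.

A \emph{solution} is a continuous field satisfying \eqref{eq:mild} in the sense of Walsh \cite{Walsh}, adapted to a filtration indexed by time for which $W$ is a white noise. It is \emph{strong} if it is adapted to the filtration of $W$. \emph{Pathwise uniqueness} means that two solutions on one filtered space with the same noise coincide.

The usual argument by localization, the Burkholder--Davis--Gundy (BDG) inequality and Gronwall's lemma shows that every solution satisfies
\begin{equation}\label{eq:mom}
\Big\|\sup_C|u|\Big\|_p\lesssim1,\qquad \|u(z)-u(z')\|_p\lesssim|z-z'|^{1/2},\qquad z,z'\in C,
\end{equation}
for each cone $C$ and each $p<\infty$. The constants depend on the coefficient only through its linear growth bound.

We use Kolmogorov's criterion in scaled form: if $\|X(z)-X(z')\|_p\le c(|z-z'|/\delta)^\alpha$ on a square of side $\delta$, with $\alpha p>2$, then the oscillation of $X$ on this square has $L^p$ norm $\lesssim c$. We also recall that the terminal value $\cn$ of a continuous martingale started at $0$ satisfies
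\begin{equation}\label{eq:exp}
\PP\big(|\cn|\ge\xi\sqrt v,\ \langle\cn\rangle\le v\big)\le2e^{-\xi^2/2},\qquad \xi,v>0.
\end{equation}

\begin{remark}\label{rem:YW}
Two solutions, possibly on different spaces, can be realized with a common noise $W$ so as to be conditionally independent given $W$. They are then solutions for their joint filtration. Indeed, the conditional law of each of them up to time $t$ depends only on the noise up to time $t$. This is the Yamada--Watanabe coupling, see \cite{YW,Kurtz}. If the coupled solutions agree almost surely on a set, then their restriction to this set is a function of $W$.
\end{remark}

\subsection{Causal solutions}
A closed set $\Gamma\subset\HH$ is a \emph{past set} if $C(z)\subset\Gamma$ for all $z\in\Gamma$. In the next definition the noise may be $\R^2$-valued.

\begin{definition}
A causal filtration is an increasing family of complete $\si$-fields $\cg_\Gamma$, indexed by past sets, such that the noise in $\Gamma$ is $\cg_\Gamma$-measurable and the noise outside $\Gamma$ is independent of $\cg_\Gamma$. A field $f$ is causal if each $f(z)$ is $\cg_{C(z)}$-measurable, its paths are continuous almost everywhere, and $\sup_C|f|$ has all moments for each cone $C$. A solution is causal if it is a causal field for some causal filtration.
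\end{definition}

The past sets $\{s\le\cdot\}$, $\{a\le\cdot\}$ and $\{b\le\cdot\}$ define three ordinary filtrations. The Walsh integral $\int_{C(z)}f\,dW$ of a causal field is the same for all three. To see this, take a fine grid of squares $R$ with lower left corners $z_R\in\HH$. The field $\sum_Rf(z_R)\1_R$ is predictable for each filtration, and it converges to $f$ in $L^2(\Omega\times C(z))$. So each of the three integrals is the limit of the Riemann sums $\sum_Rf(z_R)W(R\cap C(z))$.

\begin{proposition}\label{prop:exist}
Let $\si_N$ be Lipschitz functions converging uniformly to $\si$. Let $e_N$ be deterministic multiples of indicators of squares, converging uniformly to $0$. Let $u_N$ solve \eqref{eq:mild} with integrand $\si_N(u_N)+e_N$. Then $(u_N,W)$ is tight, and every limit in law is a causal solution of \eqref{eq:mild}. In particular, causal solutions exist.
\end{proposition}

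\begin{proof}
We identify $W$ with its Brownian sheet. The bounds \eqref{eq:mom} hold uniformly in $N$, which gives tightness. By Picard iteration, $u_N(z)$ is a function of the noise in $C(z)$. Hence the restriction of $(u_N,W)$ to a past set is independent of the noise outside this set, and this independence passes to the limit. By \eqref{eq:mom}, the Riemann sums for $\int_{C(z)}\si(u_N)dW$ converge in $L^2$ uniformly in $N$. Since $\si_N+e_N-\si\to0$ uniformly, the equation passes to the limit as well.
\end{proof}

\subsection{Calculus along characteristics}\label{sec:calc}
Let $f$ be causal and $X(z)=\int_{C(z)}f\,dW$. For each $b$, the process $X(\cdot,b)$ is a continuous martingale for the filtration indexed by $a$. Its bracket has density
\[
A^X(a,b)=\int_{-a}^b|f(a,b')|^2\,db',
\]
and cross brackets follow by polarization. Observe that $A^X$ is nondecreasing in $b$. This is the sense in which roughness is never lost.

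These martingales can be averaged over $b$. If $\varphi$ is bounded and predictable in $a$, and $J$ is a bounded interval, the stochastic Fubini theorem and Minkowski's inequality show that $\cn=\int_Jdb\int\varphi(a,b)\,d_aX(a,b)$ is a continuous martingale with
\begin{equation}\label{eq:avg}
\frac{d\langle\cn\rangle}{da}\le\Big(\int_J|\varphi(a,b)|\,A^X(a,b)^{1/2}\,db\Big)^2 .
\end{equation}
The same statements hold with $a$ and $b$ exchanged.

A causal solution $u$ is therefore a semimartingale in each variable, with locally bounded drift. The densities of its brackets in $a$ and in $b$ are
\[
A(a,b)=\int_{-a}^b\si(u(a,b'))^2\,db',\qquad B(a,b)=\int_{-b}^a\si(u(a',b))^2\,da'.
\]

\begin{lemma}\label{lem:occ}
Let $u$ be a causal solution, and let $J\times\{b\}$ be a segment of length $\delta\le1$ in a fixed cone. For every bounded integrable $f\ge0$ and every $p<\infty$,
\[
\Big\|\int_Jf(u(a,b))A(a,b)\,da\Big\|_p\lesssim\|f\|_{L^1}\,\delta^{1/2}.
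\]
The analogous bound holds in the variable $b$.
\end{lemma}

\begin{proof}
Choose $\phi$ with $\phi''=f$ and $|\phi'|\le\|f\|_{L^1}$. By the It\^o--Tanaka formula, half of the integral equals the increment of $\phi(u)$ over $J$ minus $\int_J\phi'(u)\,d_au$. Both terms are bounded as claimed by the BDG inequality.
\end{proof}

\begin{remark}\label{rem:origin}
Call $z_0=(a_0,b_0)$ an \emph{admissible origin} if $b_0$ is deterministic, $a_0\ge-b_0$ is bounded, and $\{a_0\le a\}\in\cg_{C(a,b_0)}$ for all $a\ge-b_0$. Then $a_0$ is a stopping time for the filtration indexed by $a$, and it is known at time $b_0$ in the filtration indexed by $b$. Hence the statements of this subsection remain true in coordinates centered at $z_0$, for $a,b\ge0$. So does the increment bound in \eqref{eq:mom}, by the BDG inequality.
\end{remark}

\section{Wave equations: setting and the case $\ka\ge\frac12$}\label{sec:uniq}

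\subsection{Setting}
Since $\si$ is even, we may replace $(u,W)$ by $(-u,-W)$. It is thus enough to prove Theorem \ref{thm:main} under the following assumption.

\begin{hypothesis}\label{hyp:data}
We have $u_0(x)>0$ for all $x\in\R$.
\end{hypothesis}

From $|1-\xi^\ka|\le|1-\xi|^\ka\wedge|1-\xi|$ for $\xi\ge0$, we get
\begin{equation}\label{eq:elem}
|\si(\xi+d)-\si(\xi)|\le|d|^\ka\wedge\big(|d|\,|\xi|^{\ka-1}\big).
\end{equation}
Every characteristic starts on the line $s=0$, where $\si(u)>0$. Therefore, under Hypothesis \ref{hyp:data},
\begin{equation}\label{eq:nondeg}
A(z)>0\quad\text{and}\quad B(z)>0\qquad\text{whenever } s(z)>0 .
\end{equation}
Thus $u$ is rough even at its zeros. The next lemma shows that zeros do occur.

\begin{lemma}\label{lem:sign}
Assume Hypothesis \ref{hyp:data}. If $u$ is a solution and $s(z_1)>0$, then $\PP(u(z_1)<0)>0$.
\end{lemma}

\begin{proof}
Write $z_1=(a_1,b_1)$, fix $K>0$, and set $U_\delta=C(z_1)\cap\{s\le\delta\}$. By Girsanov's theorem, $d\hat W=dW+K\delta^{-1}\1_{U_\delta}dz$ is a white noise under an equivalent measure $\hat\PP$. The density has all moments, so $\sup_{C(z_1)}|u|$ still has all moments. We have
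\[
u(z)=I(z)-\frac K\delta\int_{C(z)\cap U_\delta}\si(u)\,dz'+\int_{C(z)}\si(u)\,d\hat W .
\]
For $z\in U_\delta$ the area of $C(z)$ is at most $\delta^2$. Hence
\[
\sup_{U_\delta}\|u-I\|_{L^2(\hat\PP)}\le(K+1)\,\delta\,\sup_{U_\delta}\|\si(u)\|_{L^2(\hat\PP)} .
\]
As $\si$ grows at most linearly, the left side tends to $0$ with $\delta$. Consequently
\[
\lim_{\delta\to0}\hat\EE\,u(z_1)=I(z_1)-K\int_{-b_1}^{a_1}\si(I(a,-a))\,da .
\]
This is negative for large $K$, and the claim follows from the equivalence of the measures.
\end{proof}

\subsection{Pathwise uniqueness}
The proof compares an arbitrary solution with a causal one. Only the latter needs to satisfy an occupation estimate.

\begin{proof}[Proof of Theorem \ref{thm:main}(A)]
Let $u$ be a causal solution and $u'$ any solution, coupled as in Remark \ref{rem:YW}. Set $D=u'-u$ and $H=\si(u')-\si(u)$. Fix a cone $C_*=C(z_*)$. For small $\ep>0$ let $\ell=\log(1/\ep)$. By \eqref{eq:elem},
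\begin{equation}\label{eq:V}
|H|\le\ep^\ka+V|D|,\qquad\text{where}\quad V=(|u|\vee\ep)^{\ka-1}.
\end{equation}

\noindent\emph{Step 1: Size of the potential.}
By Hypothesis \ref{hyp:data} and \eqref{eq:nondeg}, the random variable $\la=\frac12\min_{C_*}(|u|+A)$ is positive. Let $f_\ep(\xi)=(|\xi|\vee\ep)^{-1}\1_{\{|\xi|\le1\}}$, so that $\|f_\ep\|_{L^1}\lesssim\ell$. We have $A\ge\la$ wherever $|u|\le\la$. Since $\ka\ge\frac12$, it follows that
\[
V^2\le1+\la^{-1}+\la^{-1}f_\ep(u)A\qquad\text{on } C_* .
\]
For a square $R$ of side $\delta\le1$, Lemma \ref{lem:occ} gives $\|\int_{R\cap C_*}f_\ep(u)A\,dz\|_{12}\lesssim\ell\delta^{3/2}$. There are $O(\delta^{-2})$ dyadic squares of side $\delta$ meeting $C_*$, and $\delta^{-2}(\delta^{1/4})^{12}$ is summable over dyadic $\delta$. Therefore the random variables
\[
K_\ep=\sup_{\delta\le1}\ \sup_{R\text{ of side }\delta}\ \frac1{\ell\,\delta^{5/4}}\int_{R\cap C_*}V^2\,dz
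\]
form a tight family as $\ep\to0$.

Fix $K>0$. The same supremum, with the integrals restricted to $\{s(z)\le t\}$, is adapted, nondecreasing and left continuous in $t$. Let $\tau$ be the infimum of the $t$ for which it exceeds $K$. The measure $\mu(dz)=V^2\1_{C_*}\1_{\{s<\tau\}}dz$ then satisfies
\begin{equation}\label{eq:mu}
\mu(R)\le K\ell\,\delta^{5/4}
\end{equation}
for all squares of side $\delta\le1$. Moreover $\tau=\infty$ on $\{K_\ep\le K\}$.

\smallskip
\noindent\emph{Step 2: A weighted estimate.}
Let $\tilde H=H\1_{C_*}\1_{\{s<\tau\}}$ and $\tilde D(z)=\int_{C(z)}\tilde H\,dW$ for $z\in\R^2$. Then $\tilde D=D$ on $C_*\cap\{s\le\tau\}$. For $\ga\ge1$ set $Z=\sup_{C_*}e^{-\ga s}|\tilde D|$, which has all moments. By \eqref{eq:V},
\[
\tilde H^2dz\le2\ep^{2\ka}\1_{C_*}dz+2Z^2e^{2\ga s(z)}\mu(dz).
\]
Cover $C_*$ by $O(\ga^2)$ squares of side $1/\ga$ which meet it. Consider one of them, with upper right corner $\bar z$, and two of its points $z,z'$ at distance $\delta$ in the maximum norm. Tile $C(\bar z)$ by squares of side $1/\ga$. Cover $C(z)\triangle C(z')$ by two strips of squares of side $\delta$. Summing geometric series in \eqref{eq:mu}, we obtain
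\begin{align*}
e^{-2\ga s(\bar z)}\int_{C(z)}\tilde H^2&\lesssim\ep^{2\ka}+K\ell\ga^{-5/4}Z^2,\\
e^{-2\ga s(\bar z)}\int_{C(z)\triangle C(z')}\tilde H^2&\lesssim\ep^{2\ka}\delta+\frac{K\ell\delta^{5/4}}{\ga\delta}Z^2\le(\ga\delta)^{1/4}\big(\ep^{2\ka}+K\ell\ga^{-5/4}Z^2\big).
\end{align*}
We apply the BDG inequality in the time filtration, and then Kolmogorov's criterion with $\alpha=\frac18$ and $p=32$ on each square. Summing the $32$nd moments over the squares yields
\begin{equation}\label{eq:Z}
\|Z\|_{32}\lesssim\ga^{1/16}\ep^\ka+(K\ell)^{1/2}\ga^{-9/16}\|Z\|_{32}.
\end{equation}

\noindent\emph{Step 3: Conclusion.}
Take $\ga=\ka\ell/(2s(z_*))$. For small $\ep$ the last term of \eqref{eq:Z} can be absorbed, and so
\[
\Big\|\sup_{C_*}|\tilde D|\Big\|_{32}\le\ep^{-\ka/2}\|Z\|_{32}\lesssim\ell^{1/16}\ep^{\ka/2}\longrightarrow0 .
\]
Hence $\PP(\sup_{C_*}|D|>0)\le\limsup_{\ep\to0}\PP(K_\ep>K)$. Letting $K\to\infty$ gives $u=u'$ on $C_*$, and thus on $\HH$.

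By Remark \ref{rem:YW}, $u=\Phi(W)$ for a measurable map $\Phi$, and every solution equals $\Phi(W)$. Finally, causality gives
\begin{equation}\label{eq:local}
u(z)=\EE[u(z)\mid W]=\EE\big[u(z)\mid W|_{C(z)}\big],
\end{equation}
so the solution is strong.
\end{proof}

\section{Nonuniqueness}\label{sec:non}

Both nonuniqueness results come from a field $D=D^N$ which is created by a perturbation on a very small square. We show that it reaches a size independent of $N$.

\subsection{Prelude}
For an exponent $\nu>3$, to be chosen later, define
\[
T_n=2^{-n^2},\qquad M_n=T_n^\nu,\qquad S_n=[0,T_n]^2 .
\]
We work in the following framework, where $n_0$ is a large fixed integer.

\begin{hypothesis}\label{hyp:D}
We are given an event $\Omega_0$ and an admissible origin $z_0$. For each $N>n_0$ we are given a causal field $H=H^N$ which vanishes outside $z_0+\R_+^2$, and we set $D(z)=\int_{C(z)}H\,dW$. The supremum of $|H|$ on $z_0+S_{n_0}$ is bounded in every $L^p$, uniformly in $N$.
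\end{hypothesis}

Whenever this hypothesis is in force, coordinates are centered at $z_0$. Thus $D$ vanishes on the axes. Levels are measured by the quadratic variation $Q(R)=\int_R|H|^2dz$. The event that $D$ fails to pass from level $n+1$ to level $n$ in the allotted time is
\[
E_n=\Omega_0\cap\big\{Q(S_{n+1})\ge M_{n+1}^2,\ Q(S_n)<M_n^2\big\}.
\]
For $n_0\le m<N$ we have
\begin{equation}\label{eq:chain}
\PP\big(\Omega_0,\ Q(S_m)<M_m^2\big)\le\PP\big(\Omega_0,\ Q(S_N)<M_N^2\big)+\sum_{n=m}^{N-1}\PP(E_n).
\end{equation}
Our aim is a summable bound on $\PP(E_n)$ which is uniform in $N$. Fix a large $n<N$, and write
\[
T=T_n,\quad T'=T_{n+1},\quad M=M_n,\quad M'=M_{n+1},\quad h=T^5,\quad\theta=MT^{1/5}.
\]
No constant below depends on $n$ or $N$.

An event $F$ holds \emph{with overwhelming probability} (w.o.p.) if $\PP(E_n\setminus F)\le c_kT^k$ for every $k$. Note that only outcomes in $E_n$ count. Borrowing a notation from random matrix theory, we write $X\prec Y$ if, for every $\delta>0$, we have $|X|\le T^{-\delta}Y$ w.o.p. When $X$ and $Y$ depend on points of $S_n$, the inequality is required at all points simultaneously. Factors $2^{cn}$, such as $T/T'$ and $M/M'$, are $\prec1$.

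\subsection{Regularity estimates}
We first bound the increments of $D$ on a given level.

\begin{lemma}\label{lem:mod}
For $0\le a'\le a\le T$ and $0\le b\le T$, we have
\begin{equation}\label{eq:mod}
|D(a,b)-D(a',b)|\prec Q([a',a]\times[0,T])^{1/2}+MT^{10}.
\end{equation}
In particular $|D|\prec M$ on $S_n$.
\end{lemma}

\begin{proof}
The increment is the terminal value of a martingale whose bracket is at most $Q([a',a]\times[0,T])$. On $E_n$ this is less than $M^2$. Apply \eqref{eq:exp} with $\xi=T^{-\delta}$ to the $O(n^2)$ dyadic values of $v$ between $M^2T^{20}$ and $2M^2$. A union bound gives \eqref{eq:mod} on a grid of mesh $T^k$, for any fixed $k$. By Hypothesis \ref{hyp:D} and Kolmogorov's criterion, $\sup|H|$ and the $\frac13$-H\"older norm of $D$ are $\prec1$. Taking $k$ large, we can therefore pass from the grid to all points.
\end{proof}

Divide $S_n$ into columns $[ih,(i+1)h)\times[0,T]$ and into rows of the same width. The intersection of a column and a row is a \emph{cell}. A column is \emph{heavy} if it is the first one, or if its union with the preceding column has $Q$-mass larger than $M^2T^{1/2}$. Otherwise it is \emph{light}. Rows are classified in the same way. Let $L$ be the set of $a\in[0,T']$ whose column is light. Lemma \ref{lem:mod} implies that, w.o.p.,
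\begin{equation}\label{eq:light}
|D(a,b)-D(a',b)|\le\theta\qquad\text{for } a\in L,\ a'\in[a-h,a],\ b\in[0,T].
\end{equation}

\begin{lemma}\label{lem:spread}
Assume that $Q(R)\prec M^2T^{3/2}$, simultaneously for all cells $R$. Then w.o.p. either
\begin{equation}\label{eq:seed}
\int_LA^D(a,T')\,da\ge\tfrac13M'^2,
\end{equation}
or the corresponding inequality for rows holds.
\end{lemma}

\begin{proof}
On $E_n$ there are at most $3T^{-1/2}$ heavy columns, and at most as many heavy rows. The cells where they meet have total mass $\prec M^2T^{1/2}$, which is less than $M'^2/3$ w.o.p. Since $Q(S_{n+1})\ge M'^2$, the light columns or the light rows carry a mass at least $M'^2/3$ inside $S_{n+1}$.
\end{proof}

By Remark \ref{rem:origin}, the estimates below are symmetric in the two variables. So we shall only treat the alternative \eqref{eq:seed}.

To convert the roughness \eqref{eq:seed} into size, we use the convex function $\Psi(\xi)=\theta\big(\sqrt{\theta^2+\xi^2}-\theta\big)$. It satisfies
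\begin{equation}\label{eq:Psi}
0\le\Psi(\xi)\le\theta|\xi|\wedge\tfrac12\xi^2,\qquad|\Psi'(\xi)|\le\theta\wedge|\xi|,\qquad\Psi''(\xi)\ge\tfrac13\1_{\{|\xi|\le\theta\}} .
\end{equation}
Thus $\Psi$ is quadratic on the increments in \eqref{eq:light}, while its small slope keeps martingale terms small. Given a bounded continuous causal weight $\pi\ge0$, set for $j=0,1,2$
\[
P_j(a,b)=\int_0^ae^{-(a-a')/h}\,\pi(a',b)\,\Psi^{(j)}\big(D(a,b)-D(a',b)\big)\,da' .
\]
Apply It\^o's formula for each $a'$ and integrate over $a'$. Since $\Psi(0)=0$, we get
\begin{equation}\label{eq:dP}
d_aP_0=\Big(\tfrac12P_2A^D-\frac{P_0}h\Big)da+P_1\,d_aD .
\end{equation}
In addition, the inequality $\Psi(\xi-\xi')\le\xi^2+\xi'^2$ gives, for each $b$,
\begin{equation}\label{eq:schur}
\int_0^T\pi P_0\,da\le\Big(\sup_{a\le T}\int_0^Te^{-|a-a'|/h}\pi(a',b)\,da'\Big)\int_0^T\pi D^2\,da .
\end{equation}
From now on $\iint$ denotes integration over $a\in[0,T]$ and $b\in[T',T]$.

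\subsection{Vanishing initial data}
In this case the constant weight is sufficient.

\begin{proof}[Proof of Theorem \ref{thm:zero}]
\emph{Step 1: Setting.}
Take $z_0=(0,0)$, $\Omega_0=\Omega$ and $\nu=7/(2-2\ka)$, so that $M^{2-2\ka}=T^7$. Let $D=D^N$ solve the Lipschitz equation
\[
D(z)=\int_{C(z)}H\,dW,\qquad H=|D|\,(|D|\vee M_N)^{\ka-1}+\frac{M_N}{T_N}\1_{S_N}.
\]
By uniqueness for this equation, $D$ and $H$ vanish outside $\R_+^2$. Hence Hypothesis \ref{hyp:D} holds. Clearly $Q(S_N)\ge M_N^2$.

For $n<N$ we have $M_N\le M$ and $M_N/T_N\le M/T$. Since $|D|\prec M$, it follows that on $S_n$
\begin{equation}\label{eq:two}
H^2\prec M^2T^{-7}\qquad\text{and}\qquad D^2\prec T^7H^2 .
\end{equation}
The first bound gives $Q(R)\prec M^2T^3$ for all cells, so Lemma \ref{lem:spread} applies.

\smallskip
\noindent\emph{Step 2: Crossing a level.}
Take $\pi=1$. Integrating \eqref{eq:dP}, we find
\[
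\cj:=\frac12\iint P_2A^D=\int_{T'}^TP_0(T,b)\,db+\frac1h\iint P_0-\cn,
\]
where $\cn=\int_{T'}^Tdb\int_0^TP_1\,d_aD$. The first term on the right is $\prec hT\theta M$ by \eqref{eq:Psi}. The second is at most $2\iint D^2\prec T^7M^2=hT^2M^2$, by \eqref{eq:schur} and \eqref{eq:two}. Since $|P_1|\le h\theta$, inequality \eqref{eq:avg} gives $\langle\cn\rangle\le(hT\theta M)^2$ on $E_n$. Hence $\cn\prec hT\theta M$ by \eqref{eq:exp}. Altogether,
\[
\cj\prec hTM^2\,T^{1/5}.
\]

On the other hand, \eqref{eq:light} and \eqref{eq:Psi} give $P_2(a,b)\gtrsim h$ for $a\in L$. Also $A^D(a,b)\ge A^D(a,T')$ for $b\ge T'$. Under \eqref{eq:seed} we thus have $\cj\gtrsim hTM'^2$. The two bounds are incompatible for large $n$, because $M/M'\prec1$. We conclude that $\PP(E_n)\lesssim T_n$.

\smallskip
\noindent\emph{Step 3: Conclusion.}
By \eqref{eq:chain}, $\PP(Q(S_m)<M_m^2)\lesssim T_m$ uniformly in $N$. By Proposition \ref{prop:exist}, a subsequence of $D^N$ converges in law to a solution $u$ with zero data. Along it, $Q(S_m)$ converges in law to $\int_{S_m}|u|^{2\ka}dz$. Therefore
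\[
\PP\Big(\int_{S_m}|u|^{2\ka}dz<M_m^2\Big)\lesssim T_m
\]
for all large $m$, and $\PP(u\equiv0)=0$. The zero field is a second solution with the same noise.
\end{proof}

\subsection{Perturbation at a zero}\label{sec:pert}
For the rest of the paper we assume Hypothesis \ref{hyp:data} and $\ka<\frac12$. We shall prove the following statement.

\begin{theorem}\label{thm:nostrong}
Let $u$ be a causal solution and $C_*$ a cone. Then the restriction of $u$ to $C_*$ is not a function of $W$.
\end{theorem}

We argue by contradiction, and consider fields on $C_*$ only. Suppose that $u=\Phi(W)$. By \eqref{eq:local}, each $u(z)$ is a function of the noise in $C(z)$. Let $\tilde W$ be an independent white noise. We use the causal filtration generated by $(W,\tilde W)$.

Fix an interior point $(a_1,b_0)$ of $C_*$, and define an admissible origin by
\[
z_0=(a_0,b_0),\qquad a_0=a_1\wedge\inf\{a\ge-b_0:\ u(a,b_0)=0\}.
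\]
By Lemma \ref{lem:sign}, $u(z_0)=0$ with positive probability, and then $s(z_0)>0$. In view of \eqref{eq:nondeg}, we can fix a small constant $\la>0$ such that $z_0+[0,\la]^2\subset C_*$ and the event
\[
\Omega_0=\big\{u(z_0)=0,\ \text{and } \la\le A,B\le\la^{-1}\text{ on } z_0+[0,\la]^2\big\}
\]
has positive probability. We take $T_{n_0}\le\la$ and
\[
\nu=\frac6{1-2\ka},\qquad\text{so that}\quad M^{1-2\ka}=T^6 .
\]

We now rotate the noise slightly on $z_0+S_N$. Define the causal fields $e=T_N^{\nu-2}\1_{z_0+S_N}$ and $c=\sqrt{1-e^2}$, and set
\[
dW'=c\,dW+e\,d\tilde W,\qquad u'=\Phi(W'),\qquad D=u'-u .
\]
By L\'evy's characterization, $W'$ is a white noise. Thus $(u',W')$ has the law of $(u,W)$, and $u'$ is a causal field solving \eqref{eq:mild} with noise $W'$. On the event $\{z\notin z_0+\R_+^2\}$ the noises $W$ and $W'$ agree in $C(z)$, so that $D(z)=0$. Hence Hypothesis \ref{hyp:D} holds for the noise $(W,\tilde W)$, with
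\[
H=(H_1,H_2)=\big(c\,\si(u')-\si(u),\ e\,\si(u')\big).
\]
A direct computation gives
\begin{equation}\label{eq:H}
|H|^2=(\si(u')-\si(u))^2+2(1-c)\si(u)\si(u')=(\si(u')-c\,\si(u))^2+e^2\si(u)^2 .
\end{equation}
For $n<N$ we have $0\le1-c\le e^2\le M^2T^{-4}$.

From now on coordinates are centered at $z_0$. We need three more scales:
\[
r=MT^{-1/4},\qquad y=(\la h/2)^{1/2},\qquad\rho=2^{-n/2}T^{1/2}.
\]
Since $M\le T^6$, the ratios $r/y$, $y/\rho$ and $T/\rho$ tend to $0$. Let $\chi\ge0$ be the tent function supported on $[r,2r]$ with integral $1$. Let $g$ be the convolution of $\chi$ with $\frac y2e^{-|\xi|/y}$. Then $g$ is a positive $C^2$ function, and
\begin{equation}\label{eq:g}
g''=\frac g{y^2}-\chi,\qquad|g'|\le\frac gy,\qquad\|g\|_{L^1}=y^2,\qquad g\gtrsim y\ \text{ on }[-2y,2y].
\end{equation}
We write $A^{uD}(a,b)=\int_0^b\si(u)H_1\,db'$ for the density of the cross bracket of $u(\cdot,b)$ and $D(\cdot,b)$.

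\begin{lemma}\label{lem:upper}
The following bounds hold on $S_n$ and for all cells $R$:
\begin{gather}
\int_0^Te^{-|a-a'|/h}\chi(u(a',b))\,da'\prec y,\qquad\int_0^Tg(u(a,b))\,db\prec y^2T^{1/2},\label{eq:up1}\\
Q(R)\prec M^2T^{3/2},\qquad A^{uD}\prec M,\qquad\chi(u)D^2\prec T^{23/4}|H|^2.\label{eq:up2}
\end{gather}
\end{lemma}

\begin{proof}
Let $f\ge0$ be a bounded integrable function such that its Lipschitz constant and $1/\|f\|_{L^1}$ are at most a fixed power of $1/T$. Let $J$ be $[0,T]$ or one of the intervals $[ih,(i+1)h]$. We claim that
\begin{equation}\label{eq:occ}
\int_Jf(u(a,b))\,da\prec\|f\|_{L^1}|J|^{1/2},
\end{equation}
simultaneously in $J$ and $b$, and likewise with $a$ and $b$ exchanged. Since $A\ge\la$ on $\Omega_0$, this follows for $b$ in a grid of mesh $T^k$ from Lemma \ref{lem:occ} with large $p$. It extends to all $b$ by the H\"older continuity of $u$, once $k$ is large. The choices $f=\chi$ and $f=g$ give \eqref{eq:up1}.

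By \eqref{eq:elem} and $|D|\prec M$, we have
\[
|\si(u')-\si(u)|\prec M(|u|\vee M)^{\ka-1}.
\]
Because $\ka<\frac12$, the function $f(\xi)=M^2(|\xi|\vee M)^{2\ka-2}$ satisfies $\|f\|_{L^1}\asymp M^{1+2\ka}=M^2T^{-6}$. Hence \eqref{eq:H} and \eqref{eq:occ} give
\[
Q(R)\prec M^2T^{-6}h^{3/2}+M^2T^{-4}h^2\lesssim M^2T^{3/2}.
\]
Next, $((|\xi|\vee M)^{\ka-1}-1)_+$ has $L^1$ norm of order $1$. So \eqref{eq:occ} also yields
\[
A^{uD}\prec M\int_0^T(|u|\vee M)^{\ka-1}db+M^2T^{-3}\prec M .
\]
Finally, $|D|\le r$ w.o.p. If moreover $\chi(u)\ne0$, then $u$ and $u'$ lie in $[0,3r]$, and \eqref{eq:H} shows that $|H|\ge\ka(3r)^{\ka-1}|D|$. As $\chi\le2/r$, we get $\chi(u)D^2\lesssim r^{1-2\ka}|H|^2\le T^{23/4}|H|^2$.
\end{proof}

\subsection{Estimates for crossing times}
We first show that nearly all characteristics leaving $S_{n+1}$ spend enough time near the zeros of $u$. Set
\[
\Lambda(a)=\int_{T'}^T\chi(u(a,b))\,db .
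\]

\begin{lemma}\label{lem:lower}
There is an event $G_n$, with $\PP(\Omega_0\setminus G_n)\lesssim n^32^{-n/2}$, on which the set $\{a\in[0,T']:\Lambda(a)<\la\rho/8\}$ has Lebesgue measure at most $T^6$.
\end{lemma}

\begin{proof}
\emph{Step 1: Many sign changes.}
Divide $[0,T']\times[0,T]$ into $2^{2n+1}$ squares of side $T'$. On each of them the oscillation of $u$ has $L^6$ norm $\lesssim T'^{1/2}\le2^{-n/2}\rho$. So all these oscillations are at most $\rho$, except with probability $O(2^{-n})$.

Let $X(b)$ be the martingale part of $u(0,b)-u(0,T')$ for $b\in[T',T]$. The drift is $O(T)$, and $u(0,0)=0$ on $\Omega_0$. On $\Omega_0$, outside the exceptional event, we thus have
\[
|u(a,b)-X(b)|\le3\rho\qquad\text{for } a\in[0,T'],\ b\in[T',T].
\]
The process $X$ is a time-changed Brownian motion, whose clock reaches $\la T/2$ on $\Omega_0$. The time which a Brownian motion needs for $n^3+1$ alternating visits to $4\rho$ and $-4\rho$ has the law of the hitting time of $(8n^3+4)\rho$. It exceeds $\la T/2$ with probability $\lesssim n^3\rho T^{-1/2}=n^32^{-n/2}$.

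We obtain an event $G_n'\subset\Omega_0$ with $\PP(\Omega_0\setminus G_n')\lesssim n^32^{-n/2}$ and the following property. On $G_n'$, for every $a\le T'$, the process $|u(a,\cdot)|$ passes from $0$ to $\rho$ at least $n^3$ times during $[T',T]$.

\smallskip
\noindent\emph{Step 2: From sign changes to occupation time.}
Fix $a\le T'$, and let $\phi(\xi)=\int|\xi-\eta|\chi(\eta)d\eta$. Then $\phi''=2\chi$, $|\phi'|\le1$ and $|\phi(\xi)-|\xi||\le2r$. By It\^o's formula,
\[
\phi(u(a,b))=X'(b)+\int_{T'}^b\chi(u)B\,db'+O(T),
\]
where $X'$ is a continuous martingale with $X'(T')\ge0$. On $\Omega_0\cap\{\Lambda(a)<\la\rho/8\}$ the integral is at most $\rho/8$. Hence $|X'-|u||\le\rho/4$ on this event, for large $n$.

Consider the nonnegative martingale obtained by stopping $X'+\rho/2$ when it hits $0$. On $G_n'\cap\{\Lambda(a)<\la\rho/8\}$ it is never stopped, and it upcrosses $[\frac34\rho,\frac54\rho]$ at least $n^3$ times. By optional stopping, each new upcrossing has conditional probability at most $\frac35$. Therefore
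\[
\PP\big(G_n',\ \Lambda(a)<\la\rho/8\big)\le(3/5)^{n^3}.
\]
We integrate over $a$ and apply Markov's inequality. This proves the lemma, since $T^{-6}(3/5)^{n^3}\lesssim2^{-n}$.
\end{proof}

We come to the main estimate. The weight $\pi=\chi(u)$ restricts $P_0$ to past points where $u$ is almost zero. Multiplying by $g(u)$ imposes the same restriction on the present point, because of the first identity in \eqref{eq:g}.

\begin{proposition}\label{prop:level}
In the setting of Section \ref{sec:pert}, we have $\PP(E_n)\lesssim n^32^{-n/2}$, uniformly in $N>n$.
\end{proposition}

\begin{proof}
Take $\pi=\chi(u)$. All terms will be compared with
\[
\Xi=y^3T^{1/2}M^2\asymp yT^{11/2}M^2 .
\]

\noindent\emph{Step 1: An It\^o inequality.}
Let $\bar u$ denote the martingale part of $u(\cdot,b)$. By \eqref{eq:dP} and \eqref{eq:g},
\begin{align*}
d_a\big(g(u)P_0\big)={}&\tfrac12g(u)P_2A^D\,da+g(u)P_0\Big(\frac A{2y^2}-\frac1h\Big)da-\tfrac12\chi(u)P_0A\,da\\
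&+g'(u)\big(P_0\,\partial_aI+P_1A^{uD}\big)da+g(u)P_1\,d_aD+g'(u)P_0\,d_a\bar u .
\end{align*}
On $\Omega_0$ the second term is nonnegative, by the choice of $y$. Integrating in $a$ and $b$, we get on $\Omega_0$
\begin{equation}\label{eq:key}
\cj:=\frac12\iint g(u)P_2A^D\le\cj_1+\cj_2+\cj_3+|\cn|,
\end{equation}
where
\begin{align*}
\cj_1&=\int_{T'}^T\big(g(u)P_0\big)(T,b)\,db,
&\cj_3&=\iint|g'(u)|\big(P_0|\partial_aI|+|P_1A^{uD}|\big),\\
\cj_2&=\frac1{2\la}\iint\chi(u)P_0,
&\cn&=\int_{T'}^Tdb\int_0^T\big(g(u)P_1\,d_aD+g'(u)P_0\,d_a\bar u\big).
\end{align*}

\noindent\emph{Step 2: Upper bounds.}
Set
\[
\omega(a)=Q\big([(a-n^3h)_+,a]\times[0,T]\big)^{1/2}+MT^{10}.
\]
On $E_n$ we have $\omega\le2M$. By Fubini's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:omega}
\int_0^T\omega^2\,da\prec y^2M^2,\qquad\int_0^T\omega\,da\prec T^{1/2}yM .
\end{equation}
In the definition of $P_j$, the points $a'<a-n^3h$ carry a factor at most $e^{-n^3}$, which is eventually smaller than any power of $T$. For the other points, $|D(a,b)-D(a',b)|\prec\omega(a)$ by Lemma \ref{lem:mod}. Thus \eqref{eq:Psi} and \eqref{eq:up1} give
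\begin{equation}\label{eq:P}
P_0\prec y\,\theta\,\omega(a),\qquad P_1\prec y\,(\theta\wedge\omega(a)).
\end{equation}
By \eqref{eq:g} and \eqref{eq:up1}, we also have $\int_0^T|g'(u)|\,db\prec yT^{1/2}$. It follows that
\[
\cj_1\prec y^2T^{1/2}\cdot y\theta M=\Xi\,T^{1/5}.
\]
For $\cj_2$ we use \eqref{eq:schur}, \eqref{eq:up1} and the last bound in \eqref{eq:up2}:
\[
\cj_2\prec y\iint\chi(u)D^2\prec yT^{23/4}Q(S_n)\lesssim\Xi\,T^{1/4}.
\]
Since $\partial_aI$ is bounded, $\theta\le M$ and $A^{uD}\prec M$, relations \eqref{eq:P} and \eqref{eq:omega} give
\[
\cj_3\prec yT^{1/2}\cdot yM\int_0^T\omega\,da\prec\Xi\,T^{1/2}.
\]
Finally, we apply \eqref{eq:avg} to the two parts of $\cn$. Using $A^D(a,b)\le A^D(a,T)$ and $A\le\la^{-1}$, we obtain
\[
\langle\cn\rangle\prec(y^3T^{1/2}\theta)^2\int_0^TA^D(a,T)\,da+(y^2T^{1/2}\theta)^2\int_0^T\omega^2\,da\prec(\Xi\,T^{1/5})^2 .
\]
Hence $\cn\prec\Xi\,T^{1/5}$ by \eqref{eq:exp}. Inserting these four bounds in \eqref{eq:key} yields
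\begin{equation}\label{eq:Jup}
\cj\prec\Xi\,T^{1/5}.
\end{equation}

\noindent\emph{Step 3: Lower bound.}
By \eqref{eq:up2}, Lemma \ref{lem:spread} applies. Suppose that \eqref{eq:seed} and $G_n$ hold. Let $h'=hT^{1/10}$. By the H\"older continuity of $u$, w.o.p. we have $|u(a,b)-u(a',b)|\le y$ whenever $|a-a'|\le h'$. For such points, $\chi(u(a',b))\ne0$ implies $|u(a,b)|\le2y$, and hence $g(u(a,b))\gtrsim y$.

All factors in $\cj$ are nonnegative, so we may restrict the integrals to $a\in L$ and $a'\in[a-h',a]$. These $a'$ lie in $[0,T']$, because the first column is heavy. Using \eqref{eq:light}, \eqref{eq:Psi} and $A^D(a,b)\ge A^D(a,T')$, we find
\[
\cj\gtrsim y\int_LA^D(a,T')\Big(\int_{a-h'}^a\Lambda(a')\,da'\Big)da .
\]
As $T^6\le h'/2$, Lemma \ref{lem:lower} shows that the inner integral is $\gtrsim h'\rho$. Therefore
\begin{equation}\label{eq:Jlow}
\cj\gtrsim y\,h'\rho\,M'^2\asymp\Xi\,T^{1/10}\,2^{-n/2}\,(M'/M)^2 .
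\end{equation}

\noindent\emph{Step 4: Conclusion.}
Recall that $T=2^{-n^2}$ and $M'/M=2^{-\nu(2n+1)}$. So \eqref{eq:Jup} and \eqref{eq:Jlow} are incompatible for large $n$. Thus the part of $E_n$ on which \eqref{eq:seed} holds has probability at most $\PP(\Omega_0\setminus G_n)+O(T)$. The alternative with rows is handled by exchanging $a$ and $b$, here and in Lemmas \ref{lem:upper} and \ref{lem:lower}.
\end{proof}

\subsection{Separation of solutions}
It remains to sum over the levels.

\begin{proof}[Proof of Theorem \ref{thm:nostrong}]
We first check that the perturbation reaches level $N$. By Lemma \ref{lem:occ}, the area of $\{z\in S_N:|u(z)|\le T_N\}$, multiplied by $\1_{\Omega_0}$, has expectation $\lesssim T_N^{5/2}$. So on $\Omega_0$, except with probability $O(T_N^{1/2})$, we have $\si(u)^2\ge T_N$ on half of $S_N$. In this case \eqref{eq:H} gives
\[
Q(S_N)\ge\tfrac12T_N^{2\nu-4}\,T_N^3\ge M_N^2 .
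\]
By \eqref{eq:chain} and Proposition \ref{prop:level}, we can now fix $m$ such that, for all large $N$,
\begin{equation}\label{eq:gap}
\PP\big(Q(S_m)\ge M_m^2\big)\ge\tfrac12\PP(\Omega_0)>0 .
\end{equation}

On the other hand, identify a white noise with the sequence of its coordinates in an orthonormal basis. As $N\to\infty$, $W'$ converges to $W$ in probability in $\R^{\mathbb N}$, and it always has the law of $W$. By Lusin's theorem, $\Phi$ is continuous on compact sets of probability arbitrarily close to $1$. Hence $u'=\Phi(W')$ converges to $u=\Phi(W)$ in probability, uniformly on $C_*$. By \eqref{eq:H}, $Q(S_m)\to0$ in probability. This contradicts \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(B)]
Take a causal solution from Proposition \ref{prop:exist}, and couple two copies of it as in Remark \ref{rem:YW}. If they agreed almost surely on a cone, their restriction to this cone would be a function of $W$. Theorem \ref{thm:nostrong} excludes this. A solution for which each $u(z)$ is a function of the noise in $C(z)$ would be both causal and a function of $W$, so it is excluded as well.
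\end{proof}

\begin{remark}
Three questions are not addressed here. We do not treat general initial positions with zeros. In the setting of Theorem \ref{thm:main}(B), we do not decide uniqueness in law. In the same setting, we do not exclude strong solutions which use the noise outside the light cone.
\end{remark}

\end{document}
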